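\documentclass[reqno,11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]
\newtheorem{defn}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Ia}{\mathcal I_\alpha}
\newcommand{\Av}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Dynamics of the energy-critical Hartree heat flow]{On the global dynamics of nonnegative solutions of the energy-critical Hartree heat flow in $\R^n$ with $n\ge3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

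\begin{abstract}
Let $n\ge3$ and $0<\alpha\le n$. By the nonlocal Struwe decomposition of Piccione, Yang and Zhao \cite{PYZ} and its sharp quantitative form due to Dai, Hu and Peng \cite{DHP}, a nonnegative almost critical point of the Hardy--Littlewood--Sobolev inequality is close to a sum of Talenti bubbles, and any number of bubbles can occur. In this paper we determine which of these sums are reached by the gradient flow
\[
\partial_tu=\Delta u+D_{n,\alpha}\bigl(|x|^{-\alpha}*u^p\bigr)u^{p-1},\qquad p=\frac{2n-\alpha}{n-2},
\]
where $\alpha=n$ stands for the local equation $\partial_tu=\Delta u+u^{(n+2)/(n-2)}$. We prove that every nonnegative solution with data in $H^1\cap L^\infty$, of any size and without symmetry, does one of three things: its $\dot H^1$-norm tends to infinity in finite time, it tends to zero, or it approaches a \emph{single} bubble as $t\to\infty$. If $n\ge5$, the scale and the center of this bubble converge as well. The main tool is a monotonicity formula for a weighted mean of $\log u$. It also applies in the strongly singular range $4<\alpha<n$, where the factor $u^{p-1}$ is concave and not Lipschitz.
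\end{abstract}

\maketitle

\section{Introduction}
\subsection{Motivation and main results}

This paper concerns nonnegative solutions of the energy-critical Hartree heat flow
\begin{equation}\label{flow}
\partial_tu=\Delta u+F(u),\qquad F(u):=\Ia(u^p)\,u^{p-1},\qquad x\in\R^n,
\end{equation}
where $n\ge3$, $0<\alpha\le n$, and
\[
m:=\frac{n-2}2,\qquad 2^*:=\frac{2n}{n-2},\qquad p:=\frac{2n-\alpha}{n-2},\qquad U(x):=\frac{[n(n-2)]^{m/2}}{(1+|x|^2)^{m}}.
\]
For $\alpha<n$ we put $\Ia v:=D_{n,\alpha}|x|^{-\alpha}*v$, with the constant fixed by
\begin{equation}\label{single}
\Ia(U^p)=U^{2^*-p}.
\end{equation}
We let $\mathcal I_n$ be the identity, so that $\alpha=n$ gives the energy-critical heat equation $\partial_tu=\Delta u+u^{2^*-1}$. Equation \eqref{flow} is the $L^2$-gradient flow of
\[
E(u):=\frac12\|\nabla u\|_2^2-\frac1{2p}N(u),\qquad N(u):=\int_{\R^n}\Ia(|u|^p)|u|^p\,dx .
\]
The positive critical points of $E$ are the Aubin--Talenti bubbles $U_{z,\mu}(x):=\mu^{-m}U((x-z)/\mu)$, with $z\in\R^n$ and $\mu>0$. We write $E_0:=E(U)>0$ and $N_0:=N(U)=\|\nabla U\|_2^2$. For bubbles $U_j=U_{z_j,\mu_j}$, $1\le j\le\nu$, we set
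\[
q_{ij}:=\Bigl(\frac{\mu_i}{\mu_j}+\frac{\mu_j}{\mu_i}+\frac{|z_i-z_j|^2}{\mu_i\mu_j}\Bigr)^{-m},\qquad Q:=\max_{i\ne j}q_{ij}\quad(Q:=0\text{ if }\nu=1).
\]

The static theory is well developed. A bounded nonnegative sequence along which
\[
\Gamma(u):=\|\Delta u+F(u)\|_{\dot H^{-1}}
\]
tends to zero splits, after extraction, into $\nu$ bubbles with $Q\to0$. This is due to Struwe \cite{Struwe} for $\alpha=n$ and to Piccione, Yang and Zhao \cite{PYZ} for $\alpha<n$. The optimal bound for the remainder in terms of $\Gamma(u)$ was found by Ciraolo, Figalli and Maggi \cite{CFM}, Figalli and Glaudo \cite{FG}, and Deng, Sun and Wei \cite{DSW} in the local case. Dai, Hu and Peng \cite{DHP} obtained it for all $0<\alpha<n$. One of the main reasons for studying such decompositions is to understand gradient flows. The static theorems allow every $\nu$ and every bubble tree, so the basic question is which configurations the flow actually selects.

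For $\alpha=n$ there are several partial answers. Collot, Merle and Rapha\"el \cite{CMR} classified the flow near one bubble when $n\ge7$. Wang and Wei \cite{WW} proved that finite-time blow-up of nonnegative solutions is of Type I when $n\ge7$. Resolutions into an unspecified number of bubbles were obtained by Ishiwata \cite{Ishiwata} for radial solutions and by Aryan \cite{Aryan} without symmetry. T. Kim \cite{Kim} showed that $\dot H^1$-bounded radial solutions have at most one bubble if $n\in\{3,4,5\}$. K. Kim and Merle \cite{KM} classified nonradial multi-bubble dynamics for $n\ge7$ under non-collision and nondegeneracy assumptions. For $\alpha<n$ we know of no result of these kinds.

We answer the question for nonnegative solutions, for all $n$ and $\alpha$.

\begin{defn}
A \emph{solution} on $[0,T)$ is a function $u\in C([0,T);H^1(\R^n))$ with $u\ge0$ and $u(0)\not\equiv0$, bounded on $\R^n\times[0,T']$ for each $T'<T$, that satisfies \eqref{flow} in Duhamel form. It is \emph{maximal} if it has no extension to a longer interval.
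\end{defn}

The map $F$ is order preserving on nonnegative functions and maps bounded subsets of $L^2\cap L^\infty$ to bounded subsets of $L^2\cap L^\infty$. Monotone iteration therefore produces a solution from every nonnegative nonzero datum in $H^1\cap L^\infty$. A solution that stays bounded in $\dot H^1\cap L^\infty$ up to a finite time can be extended. Solutions are positive and classical for $t>0$, and
\begin{equation}\label{energy}
E(u(t))+\int_0^t\|\partial_su\|_2^2\,ds=E(u(0)).
\end{equation}
Uniqueness is never used below.

\begin{theorem}\label{main1}
Let $n\ge3$ and $0<\alpha\le n$, and let $u$ be a maximal solution of \eqref{flow} on $[0,T)$. Then exactly one of the following holds.
\begin{enumerate}
\item[(i)] $T<\infty$ and $\|\nabla u(t)\|_2\to\infty$ as $t\uparrow T$.
\item[(ii)] $T=\infty$ and $\|\nabla u(t)\|_2\to0$ as $t\to\infty$.
\item[(iii)] $T=\infty$ and $\inf_{z,\mu}\|\nabla(u(t)-U_{z,\mu})\|_2\to0$ as $t\to\infty$.
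\end{enumerate}
\end{theorem}

\begin{theorem}\label{main2}
Let $n\ge5$ and $0<\alpha\le n$. In case \textup{(iii)} the solution is bounded on $\R^n\times[0,\infty)$, and there are $z_\infty\in\R^n$ and $\mu_\infty\in(0,\infty)$ such that
\[
\|\nabla(u(t)-U_{z_\infty,\mu_\infty})\|_2\to0,\qquad E(u(t))-E_0=o(1/t)\qquad(t\to\infty).
\]
\end{theorem}

\begin{rmk}
No bound on the energy norm is assumed. The theorems say that the flow never forms a bubble in finite time with bounded norm, and that it never ends in a tower or a cluster of bubbles. For $n\ge5$, which includes the usual Hartree nonlinearity $(|x|^{-4}*u^2)u$, every global solution converges strongly to a stationary solution.
\end{rmk}

\begin{rmk}
The hypotheses are needed, at least when $\alpha=n$. Sign-changing solutions can form a bubble in finite time \cite{Schweyer} and several bubbles in infinite time \cite{DMWtower,KM}. In dimensions three and four there are positive global solutions whose single bubble concentrates \cite{DMW3,WZZ}, as predicted by Fila and King \cite{FK}. So Theorem \ref{main2} fails there. We do not determine the blow-up rate in case (i), or the behavior of the scale in case (iii) when $n\le4$.
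\end{rmk}

\subsection{Sketch of the proof}
Constants may depend on $n$, $\alpha$ and the solution $u$. We use $\lesssim$ and $\asymp$ accordingly, and write $\jb y=(1+|y|^2)^{1/2}$.

\paragraph{\textbf{Decomposition along the flow.}}
Unless (i) holds, the total dissipation is finite. This forces every profile to be stationary. We obtain $\nu$ bubbles whose parameters move with speed $O(\|\partial_tu\|_2)$.

\paragraph{\textbf{A monotone quantity.}}
In the coordinates of one bubble write $u=Ue^f$, and integrate $f$ against $U^2\xi$, where $\xi=(|y|^2-1)/(|y|^2+1)$ generates the dilations. The linear terms cancel. The nonlinear terms are nonnegative, and $\xi$ is negative only in the unit ball. There nondegeneracy lets us absorb the loss into the other terms and the dissipation. The resulting formula says, roughly, that a bubble with no smaller bubble in its core cannot shrink. This rules out concentration in finite time, and in infinite time when $n\ge5$.

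\paragraph{\textbf{Several bubbles.}}
Positive bubbles lower the energy by interacting, whereas the energy of a global solution stays above $\nu E_0$. Together with the estimates of \cite{DHP}, this gives a \L ojasiewicz inequality, which limits how fast the bubbles can separate. When $n\ge5$ it contradicts the lower bound on the scales. When $n\le4$ the contradiction comes from the positive term in the monotonicity formula.

\subsection{Main difficulties and new ingredients}

\paragraph{\textbf{Nonlocality and the range $\alpha>4$.}}
The analysis of the local equation in \cite{WW} rests on the Giga--Kohn monotonicity formula \cite{GK}. We have no such formula for \eqref{flow}, because the Gaussian weight destroys the symmetry of the Riesz kernel. For $\alpha>4$ the factor $u^{p-1}$ is also concave. Our observation is that $F(u)/u$ is nevertheless a convex function of $\log u$ for every $\alpha$: it is an integral of the exponentials $\exp\bigl(p\log u(y')+(p-2)\log u(y)\bigr)$.

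\paragraph{\textbf{The other bubbles and the moving center.}}
The formula needs pointwise information only on a fixed multiple of one bubble core. Whatever lies outside enters with a favorable sign. The gradient term produced by the logarithm also absorbs the motion of the center.

\paragraph{\textbf{The nonlinear stability rates.}}
The distance to the sums of bubbles is in general not $O(\Gamma(u))$ \cite{FG,DSW,DHP}. We show that the loss does not affect the energy from above: $E(u)-\nu E_0\le C\Gamma(u)^2-cQ^\kappa$, where
\[
\kappa:=\frac{\min\{\alpha,n-2\}}{n-2}.
\]

\paragraph{\textbf{Comparison with previous work.}}
The principle that a positive background pushes a bubble to expand goes back to Schoen's compactness argument \cite{Schoen}, and was brought to the critical heat equation in \cite{WW}. Absorbing a drift by $|\nabla\log u|^2$ is the device of Li and Yau \cite{LY}. One-sided \L ojasiewicz inequalities near sums of bubbles, based on the interaction estimate of Bahri and Coron \cite{BC}, are the key to Brendle's work on the Yamabe flow \cite{Brendle}. For $\alpha=n$, Proposition \ref{decomp} is close to \cite{Ishiwata,Aryan}, and for $\alpha=n\ge7$ finite-time singularities are described more precisely in \cite{WW}. As far as we know, both theorems are new for every $\alpha<n$. The one-bubble conclusion for nonradial global solutions of arbitrary size is also not contained in the cited works on $\alpha=n$.

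\subsection{Organization of the paper}
Section \ref{S2} constructs the bubbles. Section \ref{S3} deduces both theorems from four propositions. Section \ref{S4} proves the monotonicity formula, and Section \ref{S5} applies it to the scales. Section \ref{S6} estimates the error function of a global solution. Appendix \ref{appA} states the results that we quote.

\section{Configuration of the Bubbles}\label{S2}

From now on $u$ is a maximal solution such that
\begin{equation}\label{H}
T=\infty,\qquad\text{or}\qquad T<\infty\ \text{ and }\ \liminf_{t\uparrow T}\|\nabla u(t)\|_2<\infty.
\end{equation}
Put
\[
g(t):=\|\partial_tu(t)\|_2,\qquad X(t):=1+\|u(0)\|_2+\int_0^tg,\qquad v^{z,\mu}(y):=\mu^mv(z+\mu y).
\]
Then $\|u(t)-u(s)\|_2\le\int_s^tg$ and $\|u(t)\|_2\le X(t)$. The equation and the quantity $\int g^2dt$ are invariant under parabolic rescaling. A \emph{frame} is a sequence $(z_k,\mu_k)$. The \emph{limit} of a sequence $v_k$ in this frame is the weak $\dot H^1$-limit of $v_k^{z_k,\mu_k}$. Let
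\[
\xi(y):=\frac{|y|^2-1}{|y|^2+1},\qquad Z^0:=U\xi,\qquad Z^a:=\partial_aU\quad(1\le a\le n),
\]
and fix a radial function $0\le\chi_0\in C_c^\infty(B_{1/2})$ with $\chi_0\not\equiv0$.

\begin{proposition}\label{decomp}
We have $\sup_t\|\nabla u(t)\|_2<\infty$ and $\int_0^Tg^2<\infty$. There exist $\nu\ge0$, $t_0\in(0,T)$, $u^*\in H^1$ and $C^1$ functions $z_j,\mu_j$ on $[t_0,T)$, $1\le j\le\nu$, such that, with $U_j=U_{z_j,\mu_j}$,
\begin{gather}
\Bigl\|u(t)-u^*-\sum_jU_j\Bigr\|_{2^*}\to0,\qquad q_{ij}\to0\quad(i\ne j)\qquad\text{as }t\uparrow T,\label{res}\\
\int(u^{z_j,\mu_j}-U)\chi_0Z^a\,dy=0\quad(0\le a\le n),\label{orth}\\
|\mu_j'|+|z_j'|\lesssim g.\label{speed}
\end{gather}
If $T<\infty$, then $\mu_j=o(\sqrt{T-t})$. If $T=\infty$, then $u^*=0$, the convergence in \eqref{res} holds in $\dot H^1$, $E(u(t))\downarrow\nu E_0$, and $\mu_j+|z_j|\lesssim X=o(\sqrt t)$.
\end{proposition}

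\begin{proof}
\textsc{Step 1.} \emph{We have $\int_0^Tg^2<\infty$, and $\|\nabla u(s_k)\|_2\le\Lambda$ for some $\Lambda$ and some sequence $s_k\uparrow T$.} For $T<\infty$ this follows from \eqref{H} and \eqref{energy}. Let $T=\infty$. Testing the equation with $u$ gives
\begin{equation}\label{nehari}
\int u\,\partial_tu=N(u)-\|\nabla u\|_2^2=(p-1)\|\nabla u\|_2^2-2pE(u).
\end{equation}
Levine's argument \cite{Levine} shows that $E(u(t))\ge0$. Indeed, suppose $E(u(t_1))<0$, and let $y(t)=\int_{t_1}^t\|u\|_2^2$. Then $y''\ge c+4p\int_{t_1}^tg^2$ with $c>0$. So $y'\to\infty$ and $yy''\ge p(y'-y'(t_1))^2$. As $p>1$, a small negative power of $y$ is eventually positive, strictly decreasing and concave, which is impossible. Hence $g\in L^2$ and $X=o(\sqrt t)$. We choose $s_k$ with $g(s_k)X(s_k)\to0$ and use \eqref{nehari}.

\textsc{Step 2.} \emph{Let $c>0$ and $t_k-c\mu_k^2\to T$, and suppose that $u$ is uniformly bounded in $\dot H^1$ on the intervals $[t_k-c\mu_k^2,t_k]$. Then the limit $V$ of $u(t_k)$ in the frame $(z_k,\mu_k)$ is zero or a bubble.} Indeed, the time derivatives of the rescaled solutions tend to zero in $L^2(\R^n\times[-c,0])$. So the rescaled solutions converge weakly to $V$ at every time in $[-c,0]$. Lemma \ref{A2} and dominated convergence in time give $\Delta V+F(V)=0$. Now apply Lemma \ref{A1}.

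\textsc{Step 3.} \emph{The solution is bounded in $\dot H^1$.} Otherwise $N(u(t))$ is unbounded, by \eqref{energy}. For a large number $\Lambda'$, let $t_k$ be the first time after $s_k$ at which $N(u)=\Lambda'$. Then $u$ is uniformly bounded in $\dot H^1$ on $[s_k,t_k]$. Apply Lemma \ref{A2} to $u(t_k)$. A profile whose scale satisfies $\mu_k^2\lesssim t_k-s_k$ is a bubble by Step 2. Let $j$ be the number of such profiles.

After extraction, every other profile has $\|u(t_k)-u(s_k)\|_2=o(\mu_k)$, and so is also a limit of $u(s_k)$. These profiles satisfy $\sum\|\nabla V\|_2^2\le\Lambda^2$, hence $\sum N(V)\le C\Lambda^{2p}$. Therefore
\[
\Lambda'\le jN_0+C\Lambda^{2p},\qquad E(u(0))\ge jE_0-C\Lambda^{2p}.
\]
This is a contradiction for large $\Lambda'$.

\textsc{Step 4.} If $T<\infty$, let $u^*$ be the $L^2$-limit of $u(t)$. Then $u^*\in H^1$ and $\|u(t)-u^*\|_2=o(\sqrt{T-t})$. If $T=\infty$, let $u^*=0$. Take any sequence $t_k\uparrow T$. A nonzero profile of $u(t_k)-u^*$ has scale $\mu_k\lesssim\|u(t_k)-u^*\|_2$, which is $o(\sqrt{T-t_k})$ or $o(\sqrt{t_k})$ respectively. Such a profile is a limit of $u(t_k)$ itself, and it is a bubble by Step 2.

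So along a subsequence $u(t_k)-u^*$ is a sum of finitely many bubbles, say $\nu$, up to $o(1)$ in $L^{2^*}$. Moreover $N(u(t_k))\to N(u^*)+\nu N_0$. Since $N(u(t))$ is continuous in $t$, the integer $\nu$ does not depend on the sequence. If $T=\infty$, then \eqref{nehari} at the times $s_k$ gives $E(u(t))\downarrow\nu E_0$. Hence $\|\nabla u(t)\|_2^2\to\nu N_0$, and the remainder tends to zero in $\dot H^1$.

\textsc{Step 5.} The matrix $\int\chi_0Z^aZ^b$ is invertible. By the implicit function theorem, \eqref{orth} has a unique solution near the parameters of each of the $\nu$ bubbles.

Conversely, fix small constants $\eta_0,\mu_*>0$. Consider the solutions $(z,\mu)$ of \eqref{orth} with $\|u(t)^{z,\mu}-U\|_{L^2(B_1)}\le\eta_0$, and with $\mu\le\mu_*$ if $T<\infty$. In any frame made of such parameters, $u(t_k)-u^*$ has a nonzero limit. So by Step 4 these are exactly the $\nu$ solutions just found, once $t$ is close to $T$. By the implicit function theorem they form $\nu$ curves of class $C^1$. Differentiating \eqref{orth} in time gives \eqref{speed}.
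\end{proof}

We say that the bubble $j$ is \emph{$R$-isolated} at time $t$ if there is no $i\ne j$ with $\mu_i\le\mu_j$ and $|z_i-z_j|\le3R\mu_j$. We put
\[
f_j:=\log\bigl(u(t)^{z_j,\mu_j}/U\bigr).
\]

\begin{lemma}\label{regular}
\textup{(a)} If $\nu=0$, or if all $\mu_j$ are bounded below by a positive constant, then $u$ is bounded on $\R^n\times[0,T)$.

\textup{(b)} Let $R\ge1$ and $\eta>0$. If $t$ is close enough to $T$ and the bubble $j$ is $R$-isolated at time $t$, then $\|f_j\|_{C^1(B_R)}\le\eta$.
\end{lemma}

\begin{proof}
We use the doubling argument of \cite{PQS}. Let $t_k\to T$, and suppose that $r_k:=u(x_k,t_k)^{-1/m}$ is $o(1)$ if $T<\infty$ and $o(\sqrt{t_k})$ if $T=\infty$. If $u>2^mr_k^{-m}$ somewhere in $B_{r_k}(x_k)\times[t_k-r_k^2,t_k]$, move to that point and repeat. The process stops at a point $(x_k',t_k')$ with
\[
r_k'\le r_k,\qquad |x_k'-x_k|\le2r_k,\qquad 0\le t_k-t_k'\le2r_k^2.
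\]
After rescaling by $r_k'$, the solution is bounded on a unit backward cylinder. Thanks to the $L^{2^*}$-bound, $F(u)$ is bounded on a smaller cylinder. By interior parabolic estimates, $u(t_k')$ has a nonzero limit in the frame $(x_k',r_k')$. Now \eqref{res} and \eqref{speed} give, along a subsequence, an index $i$ with
\begin{equation}\label{near}
\mu_i(t_k)+|z_i(t_k)-x_k|\lesssim r_k .
\end{equation}
This proves (a).

For (b), take a sequence of times tending to $T$ at which the bubble $j$ is $R$-isolated. Rescale so that the time is $0$, $z_j=0$ and $\mu_j=1$. If the rescaled solutions were unbounded on $B_{2R}\times[-1,0]$, then \eqref{near} and \eqref{speed} would give a bubble with $\mu_i(0)=o(1)$ and $|z_i(0)|\le2R+o(1)$. This contradicts isolation. So they are bounded, and interior estimates improve their weak convergence to $U$ at time $0$ to convergence in $C^1(B_R)$.
\end{proof}

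\section{Proof of the Main Theorems}\label{S3}

We keep the assumption \eqref{H} and the notation of Proposition \ref{decomp}. For $T=\infty$ we write
\[
\Gamma(t):=\Gamma(u(t)),\qquad e(t):=E(u(t))-\nu E_0=\int_t^\infty g^2 .
\]
The first two propositions below are proved in Section \ref{S5}, and the other two in Section \ref{S6}.

\begin{proposition}\label{P1}
If $T<\infty$, then $\nu=0$. If $T=\infty$ and $n\ge5$, then $\inf_{t\ge t_0}\mu_j(t)>0$ for every $j$.
\end{proposition}

\begin{proposition}\label{P2}
Let $T=\infty$. Suppose that $n=3$, or that $n=4$ and $X\lesssim t^{1/2-\ve_0}$ for some $\ve_0>0$. Then $\nu\le1$.
\end{proposition}

\begin{proposition}\label{P3}
Let $T=\infty$ and $\nu\ge1$. For large $t$,
\begin{equation}\label{loj}
e(t)+Q(t)^\kappa\lesssim\Gamma(t)^2 .
\end{equation}
If $n=4$, then $X\lesssim t^{1/2-\ve_0}$ for some $\ve_0>0$. If $n\ge5$, then $X\lesssim_\ve t^\ve$ for every $\ve>0$, and $\int^\infty\Gamma^2dt<\infty$.
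\end{proposition}

\begin{proposition}\label{P4}
If $T=\infty$, $\nu=1$ and $n\ge5$, then $(z_1(t),\mu_1(t))$ converges in $\R^n\times(0,\infty)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main1}]
Suppose that $T<\infty$ and (i) fails. Then \eqref{H} holds, and $\nu=0$ by Proposition \ref{P1}. By Proposition \ref{decomp} and Lemma \ref{regular}(a), $u$ is bounded in $\dot H^1\cap L^\infty$. So it can be extended, which contradicts maximality.

Let $T=\infty$. By Proposition \ref{decomp} it suffices to show that $\nu\le1$. For $n=3,4$ this follows from Propositions \ref{P2} and \ref{P3}. Let $n\ge5$ and suppose that $\nu\ge2$. We have $1\lesssim\mu_j\lesssim X$ and $|z_j|\lesssim X$. Hence
\[
Q\gtrsim X^{-(n-2)}\gtrsim t^{-1/2},
\]
and $\int^\infty Q^\kappa dt=\infty$. This contradicts Proposition \ref{P3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Boundedness follows from Proposition \ref{P1} and Lemma \ref{regular}(a). Convergence follows from Propositions \ref{decomp} and \ref{P4}. By Proposition \ref{P3} the nonincreasing function $e$ is integrable, so $e=o(1/t)$.
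\end{proof}

\section{A Monotonicity Formula}\label{S4}

Let $(z,\mu)$ be one of the curves $(z_j,\mu_j)$. Put
\[
w:=u(t)^{z,\mu},\qquad f:=\log(w/U),\qquad\mathfrak r:=\Delta w+F(w)=\mu^2(\partial_tu)^{z,\mu},
\]
so that $\|\mathfrak r\|_2=\mu g$. Let $\vt(t)>0$ be a function for which $\omega:=\vt\vt'$ is one of the constants $0,\pm\frac12$, and let $\ell:=\vt/\mu$.

For a number $L\ge1$, fixed below, take a smooth nonincreasing function $\psi$ with $\psi=1$ on $[0,L]$, $\psi=0$ on $[L+1,\infty)$ and $|\psi'|\le2$. Define
\[
\chi(y):=\psi(|y|/\ell)\,e^{-|y|^2/(8\ell^2)},\qquad\gamma:=\chi^2,
\]
\begin{gather*}
M(\ell):=\ell^{n-4}\int U^2\xi^2\gamma,\qquad K(\ell):=-m\int_1^\ell M(s)\,\frac{ds}s,\\
I:=\int U^2\xi\gamma f,\qquad G:=\int U^2\gamma|\nabla f|^2,\qquad J:=\ell^{n-4}I+K(\ell).
\end{gather*}
For $\ell\ge2$ we have $M\asymp1$ if $n=3$, $M\asymp\log\ell$ if $n=4$, and $M\asymp\ell^{n-4}$ if $n\ge5$. The lower bounds do not depend on $L$.

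\begin{proposition}\label{mono}
There are constants $L,\ell_0,C,c>0$, $R\ge10$ and $\eta\in(0,1)$ with the following property. At every time at which $\|f\|_{C^1(B_R)}\le\eta$ and $\ell\ge\ell_0$,
\begin{equation}\label{monoineq}
J'\ge\frac18\,\mu^{-2}\ell^{n-4}G-\frac{\omega mM}{\vt^2}-CMg^2-\frac{C(1+\ell^{n-5})}{\vt^2}.
\end{equation}
If $n=3$ and $\omega=-\frac12$, then moreover
\begin{equation}\label{mono3}
J'\ge c\,\vt^{-2}-Cg^2 .
\end{equation}
\end{proposition}

We need three lemmas.

\begin{lemma}\label{poincare}
Suppose that $|f|\le1$ on $B_1$ and $\ell\ge2$.

\textup{(a)} For $1\le r\le\ell$ we have $r^{-n}\int_{B_r}f^2\lesssim r^{n-2}G$.

\textup{(b)} If $W$ is radial and $|W|\le\chi U^2\jb y^{-2}$, then $|\int Wf|\lesssim G^{1/2}$.

\textup{(c)} If $n\ge5$, then $|I|\lesssim\ell^{1/2}G^{1/2}$.
\end{lemma}

\begin{proof}
Since $\xi<0$ on the support of $\chi_0$, condition \eqref{orth} with $a=0$ says that $e^f-1$ has mean zero against a fixed nonnegative weight. Hence $\|f\|_{H^1(B_1)}^2\lesssim G$. We also have $\int_{B_r}|\nabla f|^2\lesssim r^{2n-4}G$ for $1\le r\le\ell$. Poincar\'e's inequality on dyadic balls now gives (a).

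Let $\bar f(r)$ be the spherical mean of $f$, and let $\Omega(r)=\int_{|y|>r}W$. Then
\[
\int Wf=\int_{B_1}Wf+\bar f(1)\Omega(1)+\int_1^\infty\Omega\bar f'\,dr,\qquad\int_1^\infty\chi^2|\bar f'|^2r^{3-n}dr\lesssim G .
\]
The function $\chi$ is radially nonincreasing, so in case (b) we have $|\Omega|\lesssim\chi r^{2-n}$. The Cauchy--Schwarz inequality and $\int_1^\infty r^{1-n}dr<\infty$ give (b). For (c) take $W=U^2\xi\gamma$. Then $|\Omega|\lesssim\chi r^{4-n}$, and $\int_1^{(L+1)\ell}r^{5-n}dr\lesssim\ell$.
\end{proof}

To treat the nonlinearity we introduce
\[
\Av v:=\frac{\Ia(U^pv)}{\Ia(U^p)},\qquad d\pi(y,y'):=D_{n,\alpha}\frac{U^p(y)U^p(y')}{|y-y'|^\alpha}\,dy\,dy' .
\]
For $\alpha=n$, the operator $\Av$ is the identity and $\pi$ is the measure $U^{2^*}dy$ on the diagonal. In all cases $\pi$ is symmetric, with marginals $U^{2^*}dy$. Differentiating \eqref{single} and $-\Delta U=U^{2^*-1}$ with respect to the scale gives
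\begin{equation}\label{kernel}
p\,\Av\xi=(2^*-p)\xi,\qquad\dv(U^2\nabla\xi)=-(2^*-2)U^{2^*}\xi .
\end{equation}
Since $U^p\asymp\jb y^{\alpha-2n}$ and $n\ge3$, the elementary convolution estimate for powers gives
\begin{equation}\label{moment}
\Av(\jb\cdot^2)\lesssim\jb y^2 .
\end{equation}

Let $B:=B_\ell$ and $H(s):=e^s-1-s\ge0$. Put $s(y,y'):=pf(y')+(p-2)f(y)$, and define
\[
\widetilde H(y,y'):=\begin{cases}H(s(y,y')),&y'\in B,\\ e^{s(y,y')},&y'\notin B,\end{cases}\qquad
a(y'):=\begin{cases}H(pf(y')),&y'\in B,\\ e^{pf(y')},&y'\notin B.\end{cases}
\]
For a radius $R_2\ge2$, fixed in the next lemma, let
\[
\delta:=\|f\|_{H^1(B_{R_2})},\qquad A:=\int_{|y'|>R_2}U^{2^*}a\quad(\alpha<n),\qquad A:=0\quad(\alpha=n).
\]

\begin{lemma}\label{sign}
There are $R_2\ge2$ and $c_1,C_1>0$ such that, if $\ell$ is large and $\|f\|_{L^\infty(B_{R_2})}$ is small, then
\[
\int U^2\xi\gamma|\nabla f|^2+\iint(\xi\gamma)(y)\,\widetilde H\,d\pi\ \ge\ \tfrac12G+c_1A-C_1\delta^2 .
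\]
\end{lemma}

\begin{proof}
As $\xi\ge\frac12$ outside $B_2$, the first integral is at least $\frac12G-C\delta^2$. If $\alpha=n$, the second integrand is negative only on $B_1$, where $\widetilde H\lesssim f^2$, and we are done.

Let $\alpha<n$. By scaling, $mp\int U^p\xi=\frac\alpha2\int U^p>0$. Fix $R_1>1$ with $\int_{B_{R_1}}U^p\xi>0$. For $R_2\ge2R_1$ and $\ell$ large, and all $|y'|>R_2$,
\begin{equation}\label{far}
\int_{B_{R_1}}\frac{\xi\gamma U^p}{|y-y'|^\alpha}\,dy\ge c|y'|^{-\alpha},\qquad
\int_{B_{R_1}}\frac{U^p}{|y-y'|^\alpha}\,dy\le C|y'|^{-\alpha}.
\end{equation}
The region $|y|>R_1$ contributes a nonnegative amount, and we discard it. Where $|y|\le R_1$ and $|y'|\le R_2$ we have $\widetilde H\lesssim f(y)^2+f(y')^2$, so this region contributes at least $-C\delta^2$.

For the remaining region we use
\begin{equation}\label{Hfacts}
H(s+s')-H(s)=(e^s-1)(e^{s'}-1)+H(s'),\qquad|e^s-1|\lesssim H(s)+H(s)^{1/2}.
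\end{equation}
It follows that, for any $\ve>0$,
\[
|\widetilde H(y,y')-a(y')|\le\ve a(y')+C_\ve f(y)^2
\]
once $|f(y)|$ is small enough. We have $U^p(y')|y'|^{-\alpha}\asymp U^{2^*}(y')$ for $|y'|>R_2$. So by \eqref{far}, with $\ve$ small, this region contributes at least $c_1A-C\delta^2$.
\end{proof}

\begin{lemma}\label{core}
For every $\ve>0$ there are $R,\eta,C>0$ such that, if $\|f\|_{C^1(B_R)}\le\eta$ and $\ell\ge R$, then
\[
\delta^2\le\ve(G+A)+C\bigl(\|\mathfrak r\|_{L^2(B_R)}^2+\ell^{-2n}\bigr).
\]
\end{lemma}

\begin{proof}
Otherwise there are positive functions $w_k=Ue^{f_k}$ satisfying \eqref{orth}, and radii $\ell_k\ge R_k\to\infty$, such that $\|f_k\|_{C^1(B_{R_k})}\to0$, $\delta_k>0$, and
\[
G_k+A_k\le\delta_k^2/\ve,\qquad\|\mathfrak r_k\|_{L^2(B_{R_k})}+\ell_k^{-n}=o(\delta_k).
\]
Put $v_k=(e^{f_k}-1)/\delta_k$. Then $\|v_k\|_{H^1(B_{R_2})}\to1$ and $\int_{B_{R_k}}U^2|\nabla v_k|^2\le C$, and
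\begin{equation}\label{vk}
\dv(U^2\nabla v_k)=\frac{U\mathfrak r_k}{\delta_k}-U^{2^*}\Bigl[e^{(p-1)f_k}\,\Av\Bigl(\frac{e^{pf_k}-1}{\delta_k}\Bigr)+\frac{e^{(p-1)f_k}-e^{f_k}}{\delta_k}\Bigr].
\end{equation}
Let $\alpha<n$, $y\in B_r$ and $r'\ge2r+R_2$. By \eqref{Hfacts}, the region $|y'|>r'$ contributes to the term containing $\Av$ at most
\[
\frac{C_r}{\delta_k}\int_{|y'|>r'}U^{2^*}|e^{pf_k}-1|\le\frac{C_r}{\delta_k}\Bigl(A_k+A_k^{1/2}(r')^{-n/2}+\ell_k^{-n}\Bigr)\le C_r(r')^{-n/2}+o(1).
\]
The operator $\Av$ is bounded on $L^2(U^{2^*}dy)$, so the right side of \eqref{vk} is bounded in $L^2_{\rm loc}$. Thus a subsequence of $v_k$ converges strongly in $H^1_{\rm loc}$ to some $v$ with $\int U^2|\nabla v|^2<\infty$.

Under stereographic projection this integral is a multiple of the Dirichlet integral on $\mathbb S^n$. Since a point has zero capacity, $v\in H^1(\mathbb S^n)$, that is, $Uv\in\dot H^1(\R^n)$. Letting $k\to\infty$ and then $r'\to\infty$ in \eqref{vk}, we obtain
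\[
\dv(U^2\nabla v)+U^{2^*}\bigl(p\Av v+(p-2)v\bigr)=0 .
\]
This says that $Uv$ solves the linearized equation at $U$. By Lemma \ref{A1} and \eqref{orth}, $v=0$. This contradicts $\|v\|_{H^1(B_{R_2})}=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mono}]
\textsc{Step 1.} Since $m+y\cdot\nabla\log U=-m\xi$, we have
\[
\partial_tf=\frac{\mathfrak r}{\mu^2w}+\frac{\mu'}\mu\bigl(y\cdot\nabla f-m\xi\bigr)+\frac{z'}\mu\cdot\bigl(\nabla\log U+\nabla f\bigr).
\]
We also have
\[
\frac{\ell'}\ell=\frac\omega{\vt^2}-\frac{\mu'}\mu,\qquad\partial_t\gamma=-\frac{\ell'}\ell\,y\cdot\nabla\gamma .
\]
Let $\Xi:=(2n-4+y\cdot\nabla)(U^2\xi)$. It is radial, and $|\Xi|\lesssim U^2\jb y^{-2}$, because the leading term $|y|^{4-2n}$ is annihilated. Integration by parts gives
\[
(n-4)I-\int U^2\xi f\,y\cdot\nabla\gamma=\int U^2\xi\gamma\,y\cdot\nabla f+\int\Xi\gamma f .
\]
When we differentiate $J$, the term $-mM\mu'/\mu$ coming from $\partial_tf$ cancels against the corresponding part of $K'(\ell)\ell'$. The term with $\nabla\log U$ vanishes by symmetry. We obtain the identity
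\begin{equation}\label{exact}
J'=\mu^{-2}\ell^{n-4}\,\mathfrak B-\frac{\omega mM}{\vt^2},
\end{equation}
where
\[
\mathfrak B:=\int U^2\xi\gamma\,\frac{\mathfrak r}w+\int U^2\xi\gamma\Bigl(\mu z'+\frac{\omega y}{\ell^2}\Bigr)\cdot\nabla f+\Bigl(\frac\omega{\ell^2}-\mu\mu'\Bigr)\int\Xi\gamma f .
\]

\textsc{Step 2.} In terms of $f$,
\[
U^2\frac{\mathfrak r}w=\dv(U^2\nabla f)+U^2|\nabla f|^2+U^{2^*}\bigl(e^{(p-2)f}\Av(e^{pf})-1\bigr).
\]
The last term, integrated against $\xi\gamma$, equals $\iint(\xi\gamma)(y)(e^s-1)\,d\pi$. Write
\[
e^s-1=s\one_B(y')+\widetilde H-\one_{B^c}(y').
\]
By the symmetry of $\pi$ and \eqref{kernel}, the terms linear in $f$ are
\[
\int\xi\gamma\,\dv(U^2\nabla f)+\iint(\xi\gamma)(y)\,s\,\one_B(y')\,d\pi=-\int U^2\xi\,\nabla\gamma\cdot\nabla f+\int Wf,
\]
where
\[
W:=U^2\nabla\xi\cdot\nabla\gamma+U^{2^*}\Bigl[p\one_B\Av(\xi\gamma-\xi)+(2^*-p)\xi(\one_B-\gamma)-(p-2)\xi\gamma\,\Av\one_{B^c}\Bigr].
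\]
The function $W$ is radial. We have $|1-\gamma|+\one_{B^c}\lesssim|y|^2/\ell^2$ and $|\nabla\chi|\lesssim|y|/\ell^2$, and $\chi\gtrsim1$ on $B$. So \eqref{moment} gives $|W|\lesssim\ell^{-2}\chi U^2\jb y^{-2}$. Also
\[
\iint(\xi\gamma)(y)\one_{B^c}(y')\,d\pi\le\int_{B^c}U^{2^*}\lesssim\ell^{-n}.
\]

\textsc{Step 3.} Put
\[
\mathfrak c:=\int_{\{\gamma>0\}}U^2\gamma^{-1}\bigl|\nabla\gamma-\omega\ell^{-2}y\gamma\bigr|^2,\qquad M_0:=\ell^{4-n}M\asymp\int U^2\gamma .
\]
Lemma \ref{poincare}(b), Lemma \ref{sign} and \eqref{speed} give
\[
\mathfrak B\ge\tfrac12G+c_1A-C_1\delta^2-\mathfrak c^{1/2}G^{1/2}-C\bigl(\ell^{-2}+\mu gM_0^{1/2}\bigr)G^{1/2}-C\ell^{-n}.
\]
Apply Lemma \ref{core} with $C_1\ve\le\min\{\frac18,c_1\}$. This fixes $R$ and $\eta$; we may enlarge $R$ and decrease $\eta$ so that $R\ge R_2+10$ and Lemma \ref{sign} applies. By Young's inequality,
\begin{equation}\label{Blow}
\mathfrak B\ge\tfrac18G-2\mathfrak c-CM_0\mu^2g^2-C\ell^{-3}.
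\end{equation}
We always have
\[
\mathfrak c\lesssim\ell^{-4}\int_{B_{(L+1)\ell}}U^2|y|^2\lesssim\ell^{2-n}+\ell^{-3}.
\]
Since $\mu^{-2}=\ell^2\vt^{-2}$, \eqref{exact} and \eqref{Blow} now give \eqref{monoineq}.

Finally let $n=3$ and $\omega=-\frac12$. Then the derivative of the Gaussian cancels in $\mathfrak c$, and only $\psi'$ contributes. Hence $\mathfrak c\le C_0e^{-L^2/4}\ell^{-1}$ with an absolute constant $C_0$. We choose $L$ at the outset so large that $2C_0e^{-L^2/4}\le mM/8$ for all $\ell\ge2$. Then \eqref{exact} and \eqref{Blow} give
\[
J'\ge\bigl(\tfrac38mM-C\ell^{-2}\bigr)\vt^{-2}-Cg^2 .
\]
This is \eqref{mono3} when $\ell_0$ is large.
\end{proof}

We end this section with bounds on $J$ itself. For $|y|\ge2$,
\begin{equation}\label{fsplit}
f=\log(|y|^mw)+m\log|y|+O(1).
\end{equation}
Moreover,
\begin{equation}\label{crit}
\int(|y|^mw)^{2^*}|y|^{-n}dy=\|u\|_{2^*}^{2^*}\lesssim1 .
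\end{equation}

\begin{lemma}\label{size}
Let $n\in\{3,4\}$, $\|f\|_{C^1(B_R)}\le\eta$ and $\ell\ge\ell_0$. For every $k>0$ there is $C_k$ such that $J\le C_k-kM$. If $\vt=1$ and $u\ge c_0>0$ on $B_{L+1}(z)$, then $J\ge-C(c_0)\log^2\ell$.
\end{lemma}

\begin{proof}
Both $U^2\xi$ and $U^2\xi^2$ equal a common constant times $|y|^{4-2n}(1+O(|y|^{-2}))$ at infinity. Consider the two quantities
\[
-K(\ell)\qquad\text{and}\qquad m\ell^{n-4}\int_{|y|>2}U^2\xi\gamma\log|y| .
\]
For $n=3$ both equal $c\log\ell+O(1)$, with the same constant $c$. For $n=4$ both equal $c\log^2\ell+O(\log\ell)$, again with the same constant. So \eqref{fsplit} gives
\[
J=\ell^{n-4}\int_{|y|>2}U^2\xi\gamma\log(|y|^mw)\,dy+O(M).
\]
For the upper bound, use $\log s\le-k'+C_{k'}s^{2^*}$ with $k'$ large, together with \eqref{crit} and $\ell^{n-4}U^2\gamma\lesssim|y|^{-n}$. For the lower bound, use $|y|^mw\ge c_0\ell^{-m}$ on the domain of integration.
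\end{proof}

\section{Estimates for the Scales}\label{S5}

In this section $R$ and $\eta$ are the constants of Proposition \ref{mono}, and ``isolated'' means $R$-isolated. By Lemma \ref{regular}(b), Proposition \ref{mono} applies to isolated bubbles at times close to $T$, provided that $\ell\ge\ell_0$.

\begin{proof}[Proof of Proposition \ref{P1} for $n\ge5$]
We show that the scales are bounded below, whether or not $T$ is finite. For $T<\infty$ this forces $\nu=0$, since $\mu_j\to0$.

Suppose not. Then there are an index $j$ and times $t_k\uparrow T$ such that
\[
\ve_k:=\mu_j(t_k)=\min_i\min_{[t_0,t_k]}\mu_i\longrightarrow0 .
\]
Write $(z,\mu)=(z_j,\mu_j)$, and fix a large constant $\Lambda$. Let $s_k$ be the last time before $t_k$ at which $\mu=\Lambda\ve_k$. It exists for large $k$, and $s_k\to T$. On $[s_k,t_k]$ every bubble has scale at least $\mu/\Lambda$. Since $q_{ij}\to0$, the bubble $j$ is $R'$-isolated on this interval for every fixed $R'$, once $k$ is large.

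Take $\vt=\sqrt t$, and let $\mathcal J:=\vt^{4-n}J$. With $M_\infty=\int U^2\xi^2$ we have
\[
M=\ell^{n-4}\bigl(M_\infty+O(\ell^{-1})\bigr),\qquad(4-n)K=mM+O(\ell^{n-5}\log\ell).
\]
Consequently, uniformly on $[s_k,t_k]$,
\begin{equation}\label{Jphys}
\mathcal J=\mu^{4-n}\bigl(I-c_*+o(1)\bigr),\qquad c_*:=\frac{mM_\infty}{n-4}>0 .
\end{equation}
In $\mathcal J'=\vt^{4-n}\bigl(J'+(4-n)\omega\vt^{-2}J\bigr)$, the terms $\omega mM\vt^{-2}$ cancel. By Lemma \ref{poincare}(c), the term containing $I$ is absorbed by the first term of \eqref{monoineq}, up to an error $C\vt^{-2}\ell^{n-5}$. Hence
\[
\mathcal J'\ge-C\mu^{4-n}\bigl(g^2+t^{-1}\ell^{-1}\log\ell\bigr)\ge-C\ve_k^{4-n}\bigl(g^2+(\Lambda\ve_k)^{1/2}t^{-5/4}\bigr).
\]
Integrating, we get
\begin{equation}\label{Jcomp}
\mathcal J(s_k)\le\mathcal J(t_k)+o(1)\,\ve_k^{4-n}.
\end{equation}

At the time $t_k$, Lemma \ref{regular}(b) gives $f\to0$ locally uniformly. By \eqref{fsplit} and \eqref{crit}, the region $|y|>R'$ contributes at most $C(R')^{4-n}\log R'$ to $I$. Thus $\limsup I(t_k)\le0$.

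At the time $s_k$ we need a lower bound for $u$. Let $r=|x-z(s_k)|$ lie in $[\mu(s_k),(L+1)\sqrt{s_k}]$. Put $r'=\min\{r,\sqrt{s_k-t_0}\}$, so that $r'\asymp r$. For $s\in[s_k-r'^2,s_k-r'^2/2]$, the ball $B_{\mu(s)}(z(s))$ lies in $B_{Cr}(x)$, by \eqref{speed}. On this ball $u(s)$ is close to a bubble in rescaled $L^2$. So the integral of $F(u(s))$ over the ball is at least $c\mu(s)^m\ge c\ve_k^m$. Duhamel's formula yields
\[
u(x,s_k)\ge c\,\ve_k^m\,r^{2-n},
\]
with $c$ independent of $k$ and $\Lambda$. Therefore $f\ge-m\log\Lambda-C$ for $1\le|y|\le(L+1)\ell$, and $I(s_k)\ge-C\log\Lambda$.

Inserting both bounds in \eqref{Jphys} and \eqref{Jcomp} gives $c_*\le C\Lambda^{4-n}\log\Lambda$. This is false for large $\Lambda$.
\end{proof}

In low dimensions we first exclude towers.

\begin{lemma}\label{notower}
Let $n\in\{3,4\}$. At times close to $T$, all bubbles are isolated.
\end{lemma}

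\begin{proof}
Call $(t,j,i)$ a tower if $i\ne j$, $\mu_i\le\mu_j$ and $|z_i-z_j|\le3R\mu_j$ at time $t$. In a tower $\mu_i/\mu_j=o(1)$ as $t\to T$, because $q_{ij}\to0$. By \eqref{speed}, we then have $\mu_i\le o(1)\mu_j(t)$ on the whole interval $[t-\mu_j(t)^2,t]$.

If the bubble $i$ fails to be isolated at some time in this interval, we obtain a new tower whose larger scale is at most $\mu_j(t)/2$. We repeat this step. The time decreases by at most $2\mu_j(t)^2$ in total. The process stops, because the scales are bounded below on compact time intervals. So if the lemma fails, there are towers $(t_k,j,i)$ with $t_k\to T$ in which the bubble $i$ is isolated throughout $[t_k-\mu_j(t_k)^2,t_k]$.

Rescale so that $t_k=0$, $z_j(0)=0$ and $\mu_j(0)=1$. Then $\int_{-2}^0g^2\to0$. On $[-1,0]$ we have $\mu_i\to0$ uniformly and $|z_i|\le3R+1$. Since $u(-2)\rightharpoonup U$, comparison with the heat equation gives
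\[
u\ge c_0>0\quad\text{on }B_{3R+L+2}\times[-1,0].
\]
Apply Proposition \ref{mono} to the bubble $i$ with $\vt=1$, so that $\ell=1/\mu_i\to\infty$. On $B_\ell$ we have $w\ge c_0\ell^{-m}$. Hence $f\ge1$ on the outer half of a ball of radius $C\ell^{1/2}$. Lemma \ref{poincare}(a) gives $G\gtrsim\ell^{-m}$.

By Lemma \ref{size}, for a suitable constant $C_*$ the function $Y:=C_*-J$ satisfies $1+M\le Y\lesssim\log^2\ell$. Now \eqref{monoineq} yields
\[
\Bigl(\frac1Y\Bigr)'=\frac{J'}{Y^2}\ge\frac{c\,\ell^m}{\log^4\ell}-C(1+g^2)\qquad\text{on }[-1,0].
\]
The integral of the right side tends to infinity with $k$, whereas $0<1/Y\le1$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1} for $n=3,4$]
Suppose that $T<\infty$ and $\nu\ge1$, and consider any bubble. By Lemma \ref{notower} it is isolated near $T$.

If $n=3$, take $\vt=\sqrt{T-t}$. Then $\ell\to\infty$, and \eqref{mono3} gives $J\to+\infty$. This contradicts Lemma \ref{size}.

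If $n=4$, take $\vt=1$ and $Y=C_*-J\ge1+M$. Then \eqref{monoineq} gives $Y'\lesssim(1+g^2)Y$. So $M\asymp\log(1/\mu)$ stays bounded, which contradicts $\mu\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
Suppose that $\nu\ge2$. Take $\vt=\sqrt t$, and denote by $J_j,G_j,M_j$ the quantities attached to the bubbles $j=1,2$. Let $d=|z_1-z_2|\lesssim X=o(\sqrt t)$. For large $t$, Lemma \ref{notower} gives $\mu_1,\mu_2\le d/30$. We claim that
\begin{equation}\label{pair}
\mu_1^{2-n}G_1+\mu_2^{2-n}G_2\gtrsim d^{2-n}.
\end{equation}
Regard $f_j=\log(u/U_j)$ as a function of $x$. Then
\[
f_1-f_2=m\log\frac{\mu_1^2+|x-z_1|^2}{\mu_2^2+|x-z_2|^2}+\text{const}.
\]
The fraction is below $1/50$ on $B_{d/10}(z_1)$ and above $50$ on $B_{d/10}(z_2)$. So, whatever the constant, the mean of $(f_1-f_2)^2$ over the union of these two balls is bounded below. By Lemma \ref{poincare}(a) with $r=2d/\mu_j$, the mean of $f_j^2$ over this union is at most $C(d/\mu_j)^{n-2}G_j$. This proves \eqref{pair}.

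Adding \eqref{monoineq} for $j=1,2$, we obtain
\[
(J_1+J_2)'\ge c\,t^{(n-4)/2}d^{2-n}-C(M_1+M_2)\bigl(g^2+t^{-1}\bigr).
\]
If $n=3$, then $d=o(\sqrt t)$ shows that the right side is eventually at least $t^{-1}-Cg^2$. So $J_1+J_2\to+\infty$, which contradicts Lemma \ref{size}.

If $n=4$, then $d^{-2}\gtrsim t^{2\ve_0-1}$. Apply Lemma \ref{size} with $k$ large, and put $Y=2C_k-J_1-J_2\ge k(M_1+M_2)>0$. Then
\[
Y'\le-c\,t^{2\ve_0-1}+\ve_0\bigl(g^2+t^{-1}\bigr)Y .
\]
Hence the positive function $t^{-\ve_0}\exp\bigl(-\ve_0\int_0^tg^2\bigr)\,Y$ has derivative at most $-c\,t^{\ve_0-1}$. This is impossible.
\end{proof}

\section{Estimates for the Error Function}\label{S6}

\begin{lemma}\label{oneside}
In the setting of Lemma \ref{A3}, after decreasing $\delta_0$,
\[
E(v)-\nu E_0\le C\,\Gamma(v)^2-c\,Q^\kappa .
\]
\end{lemma}

\begin{proof}
The operator $\Ia$ is the square of a self-adjoint operator $\mathcal S$ with nonnegative kernel. So the form $\mathcal B(v_1,v_2):=\int\Ia(v_1)v_2$ is positive definite, and $N(v)=\int(\mathcal S|v|^p)^2$ is convex. Convexity and Lemma \ref{A3} give
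\begin{equation}\label{convex}
E(v)\le E(\sigma)+\|h\|_{\dot H^{-1}}\|\nabla\rho\|_2+\tfrac12\|\nabla\rho\|_2^2\le E(\sigma)+C\Gamma(v)^2+C\mathfrak h^2 .
\end{equation}
For $\nu=1$ this is the assertion. Let $\nu\ge2$. Since $2b_\alpha>\min\{\alpha,n-2\}$, we have $\mathfrak h^2=o(Q^\kappa)$. It remains to show that $E(\sigma)\le\nu E_0-cQ^\kappa$. Put
\[
\Sigma:=\sum_iU_i^p,\qquad S_1:=\sum_{i<j}\int U_i^{2^*-1}U_j,\qquad S_2:=\frac1p\sum_{i<j}\int U_i^{2^*-p}U_j^p .
\]
Then $\|\nabla\sigma\|_2^2=\nu N_0+2S_1$ and $\mathcal B(\Sigma,\Sigma)=\nu N_0+2pS_2$.

From $\sigma^p\ge\Sigma$ we get $E(\sigma)-\nu E_0\le S_1-S_2$. On the other hand, $\sigma^p\ge U_i^p+pU_i^{p-1}(\sigma-U_i)$ for each $i$. Together with positive definiteness, this gives
\[
N(\sigma)\ge2\mathcal B(\sigma^p,\Sigma)-\mathcal B(\Sigma,\Sigma)\ge\nu N_0+4pS_1-2pS_2 ,
\]
that is, $E(\sigma)-\nu E_0\le S_2-S_1$. Hence
\[
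E(\sigma)-\nu E_0\le-|S_1-S_2| .
\]
By \eqref{inter}, $S_1\asymp Q$. Likewise $S_2\asymp Q^{\alpha/(n-2)}$, with an extra factor $|\log Q|$ if $\alpha=n$. So $|S_1-S_2|\gtrsim Q^\kappa$ when $\alpha\ne n-2$. When $\alpha=n-2$ we have $p=2^*-1$ and $S_2=S_1/p$, and the same bound holds.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P3}]
Lemma \ref{oneside} applies to $u(t)$ for large $t$. The value of $Q$ for the best approximation is comparable to $Q(t)$. This gives \eqref{loj}. From now on let $n\ge4$.

\textsc{Step 1.} We bound $F(u)$ in a subcritical norm. By interpolation, $\|u\|_{n/(m+\theta)}\lesssim X^\theta$ for $0\le\theta\le1$. Use this with $\theta_1$ for the factor $u^p$ and with $\theta_2$ for the factor $u^{p-1}$. The Hardy--Littlewood--Sobolev inequality applies when $p\theta_1<\alpha/2$, and gives
\[
\|F(u)\|_r\lesssim X^\beta,\qquad\beta:=p\theta_1+(p-1)\theta_2,\qquad\frac nr=\frac{n+2}2+\beta .
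\]
Here $r\ge1$ exactly when $\beta\le m$. We have $\min\{p,\alpha/2\}+p-1>1$, since $p>1$, and $p>2$ when $\alpha<4$. So we may take $\beta=1$ if $n=4$, and some $\beta>1$ if $n\ge5$.

\textsc{Step 2.} For $\lambda>0$ let $P=e^{\lambda^2\Delta}$. Then
\[
\|(1-P)\partial_tu\|_{\dot H^{-1}}\lesssim\lambda g,\qquad\|PF(u)\|_{\dot H^{-1}}\lesssim(X/\lambda)^\beta .
\]
By Duhamel's formula and the monotonicity of $X$,
\[
\|\nabla Pu(t)\|_2\lesssim\|\nabla e^{t\Delta}u(0)\|_2+\int_0^t(t-s+\lambda^2)^{-1-\beta/2}X(t)^\beta ds\lesssim\|\nabla e^{t\Delta}u(0)\|_2+(X/\lambda)^\beta .
\]
Since $P\partial_tu=\Delta Pu+PF(u)$, optimizing in $\lambda$ gives
\begin{equation}\label{Gam}
\Gamma(t)^2\lesssim\|\nabla e^{t\Delta}u(0)\|_2^2+(gX)^{\beta'},\qquad\beta':=\frac{2\beta}{1+\beta}.
\end{equation}
The first term on the right is $O(1/t)$, and it is integrable in $t$. We have $\beta'=1$ if $n=4$, and $1<\beta'<2$ if $n\ge5$. Since $e\to0$, \eqref{loj} and \eqref{Gam} imply
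\begin{equation}\label{ode}
e\le C/t+\epsilon(t)\,gX,
\end{equation}
where $\epsilon(t)$ is bounded if $n=4$ and tends to zero if $n\ge5$.

\textsc{Step 3.} Recall that $e'=-g^2$, $X'=g$ and $X\ge1$. Let $k>0$ satisfy $k\epsilon(t)\le\frac12$ for large $t$. Then \eqref{ode} and Young's inequality give
\[
(eX^k)'\le-\tfrac14g^2X^k+C_kX^{k-2}t^{-2}.
\]
If the last term is integrable, then $\int^\infty g^2X^k<\infty$. Hence $X^{1+k/2}\lesssim\sqrt t$, that is,
\[
X\lesssim t^{1/(k+2)}.
\]
For $n=4$ we take $k$ small, and we are done.

For $n\ge5$ we take $k=2,4,6,\dots$ in turn. At each stage the previous bound $X\lesssim t^{1/k}$ gives the required integrability. So $X\lesssim t^\ve$ for every $\ve>0$. Each interval $[t/2,t]$ contains a time at which \eqref{ode} holds and $g\le2X(t)/t$. As $e$ is nonincreasing, $e(t)\lesssim t^{-1+\ve}$ for every $\ve>0$. By H\"older's inequality,
\[
\int_t^{2t}(gX)^{\beta'}\lesssim t^{1-\beta'+\ve}.
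\]
Since $\beta'>1$, \eqref{Gam} shows that $\Gamma^2$ is integrable.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P4}]
Let $\rho=u-U_1$, and let $\mathbf a=(a_0,\dots,a_n)=(\mu_1,z_1)$. The solution of \eqref{orth} depends on $u$ in a Lipschitz way. So Lemma \ref{A3} gives $\|\nabla\rho\|_2\lesssim\Gamma$. Below, $\ve$ denotes an arbitrarily small positive exponent. By Propositions \ref{P1} and \ref{P3},
\[
\mu_1\gtrsim1,\qquad|\mathbf a|\lesssim t^\ve,\qquad\int^\infty\Gamma^2<\infty,\qquad e=o(1/t).
\]

Let $Y_b=\partial_{a_b}U_1$ and $\zeta_b=Y_b\,\psi(|x|/\sqrt t)$. Then $|Y_b|+|\nabla_{\mathbf a}Y_b|\lesssim U_1$. Since $n\ge5$, direct integration gives
\begin{gather*}
\|\zeta_b\|_{\frac{2n}{n+2}}\lesssim t^{\frac14+\ve},\qquad\|\partial_t\zeta_b\|_{\frac{2n}{n+2}}\lesssim(g+t^{-1})\,t^{\frac14+\ve},\\
\|\nabla(Y_b-\zeta_b)\|_2\lesssim t^{-\frac34+\ve},\qquad\int Y_{b'}\zeta_b=c_b\delta_{bb'}+O(t^{-\frac12+\ve}).
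\end{gather*}
The constants $c_b=\|Y_b\|_2^2>0$ do not depend on $\mathbf a$.

Write $\partial_tu=\mathcal L\rho+\mathcal R$, where $\mathcal L=\Delta+F'(U_1)$ and
\begin{align*}
\mathcal R={}&\Ia\bigl(u^p-U_1^p-pU_1^{p-1}\rho\bigr)U_1^{p-1}+\Ia(U_1^p)\bigl(u^{p-1}-U_1^{p-1}-(p-1)U_1^{p-2}\rho\bigr)\\
&+\Ia(u^p-U_1^p)\,(u^{p-1}-U_1^{p-1}).
\end{align*}
The operator $\mathcal L:\dot H^1\to\dot H^{-1}$ is bounded and symmetric, and $\mathcal LY_b=0$. Hence
\[
|\langle\mathcal L\rho,\zeta_b\rangle|\lesssim\Gamma t^{-3/4+\ve}.
\]
By \eqref{single}, the absolute values of the first two terms of $\mathcal R$, integrated against $U_1$, are at most $C\int(U_1^{2^*-2}\rho^2+|\rho|^{2^*})$. For the third term we use
\[
|u^p-U_1^p|+U_1|u^{p-1}-U_1^{p-1}|\lesssim(U_1+|\rho|)^{p-1}|\rho|
\]
and the Hardy--Littlewood--Sobolev inequality. Thus $|\int\mathcal R\zeta_b|\lesssim\Gamma^2$.

Combining these bounds with \eqref{speed} and Young's inequality, we find
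\[
\Bigl|\frac d{dt}\Bigl(c_ba_b+\int\rho\zeta_b\Bigr)\Bigr|\lesssim\Gamma^2+t^{-\frac32+\ve}+g^2t^{\frac12+\ve}.
\]
The right side is integrable, because $e=o(1/t)$. So $c_ba_b+\int\rho\zeta_b$ converges.

Each interval $[t,t+t^{7/8}]$ contains a time $s$ with $\Gamma(s)^2\lesssim t^{-7/8}$. At that time $\int\rho\zeta_b=O(t^{-3/16+\ve})$. Moreover
\[
|\mathbf a(s)-\mathbf a(t)|\lesssim t^{7/16}e(t)^{1/2}\to0 .
\]
Therefore $\mathbf a(t)$ converges, and the limit of $\mu_1$ is positive.
\end{proof}

\appendix
\section{Auxiliary Results}\label{appA}

The first lemma combines classification and nondegeneracy. For $\alpha=n$ see \cite{CGS,BE}. For $\alpha<n$ see \cite[Section 1.1 and Lemma A.1]{DHP} and the references there; the nondegeneracy is due to Li, Liu, Tang and Xu \cite{LLTX}.

\begin{lemma}\label{A1}
Every nonnegative weak solution $V\in\dot H^1(\R^n)$ of $\Delta V+F(V)=0$ is zero or a bubble. Every weak solution $Z\in\dot H^1(\R^n)$ of $\Delta Z+F'(U)Z=0$ lies in the span of $Z^0,\dots,Z^n$.
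\end{lemma}

The next lemma is G\'erard's profile decomposition \cite{Gerard}. The statement on $N$ follows from it by the orthogonality of the frames and the Hardy--Littlewood--Sobolev inequality. The weak continuity of $F$ follows from Rellich's theorem and the local compactness of the Riesz potential, as in \cite[Section 6]{DHP}.

\begin{lemma}\label{A2}
Let $v_k$ be bounded in $\dot H^1$. Along a subsequence there are at most countably many frames $(z_{j,k},\mu_{j,k})$, with $q_{ij}\to0$ for $i\ne j$, in which $v_k$ has nonzero limits $V_j$, called profiles, such that
\[
\lim_{l\to\infty}\limsup_{k\to\infty}\Bigl\|v_k-\sum_{j\le l}\mu_{j,k}^{-m}V_j\Bigl(\frac{\cdot-z_{j,k}}{\mu_{j,k}}\Bigr)\Bigr\|_{2^*}=0 .
\]
Moreover, $\sum_j\|\nabla V_j\|_2^2\le\liminf_k\|\nabla v_k\|_2^2$ and $N(v_k)\to\sum_jN(V_j)$. The map $F$ is weakly sequentially continuous from the nonnegative cone of $\dot H^1$ to $\dot H^{-1}$.
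\end{lemma}

For $\alpha<n$ the following estimates are \cite[Lemmas 4.1 and 4.2, Proposition 5.5, and Theorem 1.2 for $\nu=1$]{DHP}. For $\alpha=n$ the bound on $h$ is elementary, and the bound on $\rho$ is proved in \cite{CFM,FG,DSW}. We do not need the sharp power of the logarithm.

\begin{lemma}\label{A3}
Let $\nu\ge1$. There is $\delta_0>0$ with the following property. Suppose that $v\ge0$ lies within $\dot H^1$-distance $\delta_0$ of a sum of $\nu$ bubbles whose interaction parameters are at most $\delta_0$. Then the distance from $v$ to the sums of $\nu$ bubbles is attained at some $\sigma=\sum_iU_i$. The parameters of $\sigma$ differ from the given ones by $o_{\delta_0}(1)$ in the scale-invariant sense.

Let $\rho=v-\sigma$ and $h=F(\sigma)-\sum_iF(U_i)$, and let $Q$ be the largest interaction parameter of $\sigma$. Then
\[
\|h\|_{\dot H^{-1}}\le C\mathfrak h,\qquad\|\nabla\rho\|_2\le C\bigl(\Gamma(v)+\mathfrak h\bigr).
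\]
Here $\mathfrak h=0$ if $\nu=1$, and otherwise
\[
\mathfrak h=Q^{\frac{b_\alpha}{n-2}}\bigl(1+|\log Q|\bigr),\qquad b_\alpha=\min\Bigl\{\alpha,\,n-2,\,\frac{n+2}2\Bigr\}.
\]
\end{lemma}

Finally, let $s_1,s_2>0$ with $s_1+s_2=2^*$. For small $q_{ij}$, \cite[Proposition B.2]{FG} gives
\begin{equation}\label{inter}
\int U_i^{s_1}U_j^{s_2}\asymp\begin{cases}q_{ij}^{\min\{s_1,s_2\}},&s_1\ne s_2,\\[1mm] q_{ij}^{n/(n-2)}|\log q_{ij}|,&s_1=s_2.\end{cases}
\end{equation}

\begin{thebibliography}{99}
\bibitem{Aryan} S. Aryan, \emph{Continuous in time bubbling and soliton resolution for non-radial solutions of the energy-critical nonlinear heat flow}, arXiv preprint.
\bibitem{BC} A. Bahri and J.-M. Coron, \emph{On a nonlinear elliptic equation involving the critical Sobolev exponent: the effect of the topology of the domain}, Comm. Pure Appl. Math. 41 (1988).
\bibitem{BE} G. Bianchi and H. Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. 100 (1991).
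\bibitem{Brendle} S. Brendle, \emph{Convergence of the Yamabe flow for arbitrary initial energy}, J. Differential Geom. 69 (2005).
\bibitem{CGS} L. Caffarelli, B. Gidas and J. Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. 42 (1989).
\bibitem{CFM} G. Ciraolo, A. Figalli and F. Maggi, \emph{A quantitative analysis of metrics on $\R^n$ with almost constant positive scalar curvature, with applications to fast diffusion flows}, Int. Math. Res. Not. (2018).
\bibitem{CMR} C. Collot, F. Merle and P. Rapha\"el, \emph{Dynamics near the ground state for the energy critical nonlinear heat equation in large dimensions}, Comm. Math. Phys. 352 (2017).
\bibitem{DHP} W. Dai, Y. Hu and S. Peng, \emph{On the sharp quantitative stability of critical points of the Hardy--Littlewood--Sobolev inequality in $\R^n$ with $n\ge3$}, arXiv preprint (2025).
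\bibitem{DMW3} M. del Pino, M. Musso and J. Wei, \emph{Infinite-time blow-up for the 3-dimensional energy-critical heat equation}, Anal. PDE 13 (2020).
\bibitem{DMWtower} M. del Pino, M. Musso and J. Wei, \emph{Existence and stability of infinite time bubble towers in the energy critical heat equation}, Anal. PDE 14 (2021).
\bibitem{DSW} B. Deng, L. Sun and J. Wei, \emph{Sharp quantitative estimates of Struwe's decomposition}, Duke Math. J. 174 (2025).
\bibitem{FG} A. Figalli and F. Glaudo, \emph{On the sharp stability of critical points of the Sobolev inequality}, Arch. Ration. Mech. Anal. 237 (2020).
\bibitem{FK} M. Fila and J. R. King, \emph{Grow up and slow decay in the critical Sobolev case}, Netw. Heterog. Media 7 (2012).
\bibitem{Gerard} P. G\'erard, \emph{Description du d\'efaut de compacit\'e de l'injection de Sobolev}, ESAIM Control Optim. Calc. Var. 3 (1998).
\bibitem{GK} Y. Giga and R. V. Kohn, \emph{Asymptotically self-similar blow-up of semilinear heat equations}, Comm. Pure Appl. Math. 38 (1985).
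\bibitem{Ishiwata} M. Ishiwata, \emph{On the asymptotic behavior of unbounded radial solutions for semilinear parabolic problems involving critical Sobolev exponent}, J. Differential Equations 249 (2010).
\bibitem{KM} K. Kim and F. Merle, \emph{Rigidity results in multi-bubble dynamics for non-radial energy-critical heat equation}, arXiv:2601.12517.
\bibitem{Kim} T. Kim, \emph{No bubble trees for the $1$-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in low dimensions}, arXiv:2608.22447.
\bibitem{Levine} H. A. Levine, \emph{Some nonexistence and instability theorems for solutions of formally parabolic equations of the form $Pu_t=-Au+\mathcal F(u)$}, Arch. Ration. Mech. Anal. 51 (1973).
\bibitem{LY} P. Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986).
\bibitem{LLTX} X. Li, C. Liu, X. Tang and G. Xu, \emph{Nondegeneracy of positive bubble solutions for generalized energy-critical Hartree equations}, arXiv:2304.04139.
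\bibitem{PYZ} P. Piccione, M. Yang and S. Zhao, \emph{Quantitative profile decomposition and stability for a nonlocal Sobolev inequality}, J. Differential Equations 417 (2025).
\bibitem{PQS} P. Pol\'a\v cik, P. Quittner and P. Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems. Part II: parabolic equations}, Indiana Univ. Math. J. 56 (2007).
\bibitem{Schoen} R. Schoen, \emph{On the number of constant scalar curvature metrics in a conformal class}, in Differential Geometry, Pitman Monogr. Surveys Pure Appl. Math. 52 (1991).
\bibitem{Schweyer} R. Schweyer, \emph{Type II blow-up for the four dimensional energy critical semi linear heat equation}, J. Funct. Anal. 263 (2012).
\bibitem{Struwe} M. Struwe, \emph{A global compactness result for elliptic boundary value problems involving limiting nonlinearities}, Math. Z. 187 (1984).
\bibitem{WW} K. Wang and J. Wei, \emph{Refined blowup analysis and nonexistence of Type II blowups for an energy critical nonlinear heat equation}, arXiv:2101.07186.
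\bibitem{WZZ} J. Wei, Q. Zhang and Y. Zhou, \emph{On Fila--King conjecture in dimension four}, J. Differential Equations 398 (2024).
\end{thebibliography}

\end{document}
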